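\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\osc}{osc}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\gbar}{\bar{g}}
\newcommand{\ghat}{\hat{g}}
\newcommand{\ric}{\mathrm{Ric}}
\newcommand{\scal}{\mathrm{Scal}}

\begin{document}

\title[Jang equation and scalar curvature on foliations]
{The Jang equation and positive scalar curvature on foliated manifolds}
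\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve a weighted Jang equation along the leaves of a foliation. As an application we show that a closed manifold admits a metric of positive scalar curvature if it carries a codimension one foliation whose leaves have positive scalar curvature. No assumption is made on the dimension, the fundamental group or spin structures. The result extends to a class of foliations of higher codimension, and it holds for all foliations of manifolds of dimension at most four.
\end{abstract}


\maketitle

\section{Introduction}\label{secIntro}

If the fibres of a bundle of closed manifolds carry a smooth family of metrics of positive scalar curvature, then the total space carries such a metric too: it suffices to make the base very large. It is a long-standing problem to decide whether fibrations can be replaced by foliations in this statement.

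\begin{question}\label{qMain}
Let $\cF$ be a foliation of a closed manifold $M$, and suppose that $T\cF$ carries a metric for which all leaves have positive scalar curvature. Does $M$ admit a Riemannian metric of positive scalar curvature?
\end{question}

The main evidence for a positive answer comes from index theory. Connes \cite{Connes} showed that the $\hat A$-genus of an oriented $M$ vanishes if $T\cF$ is spin. Zhang \cite{Zhang} proved the vanishing theorems of Lichnerowicz and Hitchin in this setting when $M$ is spin, and showed that $M$ cannot be a torus. In combination with the classification due to Gromov and Lawson \cite{GL} and Stolz \cite{Stolz}, this answers Question \ref{qMain} for simply connected manifolds of dimension at least five, see \cite{Zhang}, where the general question is recorded. Obstructions related to enlargeability were obtained under spin assumptions in \cite{BH}, \cite{ZhangEnl} and \cite{SWZ}, and the subject is discussed at length by Gromov in \cite{Gromov}. These results show that certain obstructions vanish. To our knowledge, the question has remained open even in codimension one, and even in dimension four.

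What distinguishes a foliation from a fibration is its holonomy. Roughly speaking, nearby leaves may move apart at an exponential rate, as they do in hyperbolic space. This produces negative curvature which survives any enlargement of the transversal directions. Connes dealt with the problem by passing from $M$ to the noncompact bundle of all transversal metrics. This is well suited to computing an index, but it does not produce a metric on $M$.

Our approach comes from general relativity. In \cite{PMT2}, Schoen and Yau proved the positive energy theorem by replacing a metric $g$ with the metric $g+df\otimes df$ of the graph of a solution to the Jang equation. Sakovich \cite{Sakovich} showed that on an asymptotically hyperbolic manifold the equation can be solved with $f$ at bounded distance from a prescribed \emph{unbounded} function, chosen so that the graph is asymptotically Euclidean. The deformation thus removes the exponential growth of the metric, while the Schoen--Yau identity keeps control of the scalar curvature. We apply this idea along the leaves of a foliation. The unbounded function is now a large multiple of the logarithm of the holonomy, and along the graph the holonomy grows at an arbitrarily small rate.

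The argument works when the growth of the linear holonomy is controlled by finitely many closed 1-forms on the leaves. In this case we say that $\cF$ has \emph{tame holonomy}, see Definition \ref{defTame}. This class contains all foliations of codimension one, all transversely conformal foliations, and all flat bundles with abelian holonomy group. Our main result is the following.

\begin{theorem}\label{thMain}
Let $M$ be a closed connected manifold of dimension $n\geq 3$ and let $\cF$ be a smooth foliation of $M$ which has codimension one or, more generally, tame holonomy. If $T\cF$ carries a metric of positive leafwise scalar curvature, then $M$ admits a Riemannian metric of positive scalar curvature.

If $T\cF$ carries a metric of nonnegative leafwise scalar curvature and $M$ admits no metric of positive scalar curvature, then some leaf is Ricci flat.
\end{theorem}

\begin{cor}\label{corFour}
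Question \ref{qMain} has a positive answer for all smooth foliations of closed manifolds of dimension at most four.
\end{cor}

In particular, every obstruction to positive scalar curvature is also an obstruction to the existence of such foliations. This includes the obstructions of Schoen and Yau on non-spin manifolds and the Seiberg--Witten invariants, see Section \ref{secPositivity}.

The foliated setting presents some difficulties that do not occur in \cite{PMT2} and \cite{Sakovich}. First, the leaves have no ends of any prescribed form, so there is nowhere to place barriers and the capillarity regularization cannot be removed. We keep it, and we show that it costs an arbitrarily small amount of scalar curvature. In return, the regularized equation has a unique solution, which for that reason depends continuously on the leaf. Second, the divergence term in the Schoen--Yau identity cannot be integrated away along noncompact leaves. We carry it along as a drift in Perelman's weighted scalar curvature \cite{Perelman} and remove it only at the very end, on $M$. Third, the solution is merely continuous in the transversal directions and has no useful bounds, so the transversal metric has to be built from large scale information alone.

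Some related work should be mentioned. A version of the Schoen--Yau identity with a capillarity term that is never removed is used by Brendle and Wang \cite{BW}. Minimal graphs of linear growth are used to study scalar curvature by Wang and Zhang \cite{WZ}, and, as far as we understand, deformations by graphs also play a role in \cite{OpenAI}. In codimension one, Connes' construction gives metrics of positive scalar curvature on long bands $M\times[0,L]$. In dimensions where $\mu$-bubbles and surgery are both available, one can expect to recover that case of Theorem \ref{thMain} by the method of \cite{Raede}. Such an argument is not possible in dimension four, where $M\times S^1$ may admit positive scalar curvature although $M$ does not \cite{Rosenberg}. Our proof uses neither minimizing hypersurfaces nor surgery. We stress that it does not settle Question \ref{qMain} for arbitrary foliations of higher codimension, see Remark \ref{remOpen}.

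The paper is structured as follows. In Section \ref{secPrelim} we fix notation, introduce the equation and discuss a model case. A priori estimates are derived in Section \ref{secApriori}, and the equation is solved in Section \ref{secExistence}. In Section \ref{secHolonomy} we study the holonomy along the graph and construct a transversal metric. Section \ref{secConformal} deals with the resulting metrics on $M$. The two parts of Theorem \ref{thMain} are proven in Sections \ref{secPositivity} and \ref{secRigidity}.

\section{Preliminaries}\label{secPrelim}

\subsection{Foliations}

Throughout, $M$ is closed and connected, and $\cF$ is a smooth foliation with leaves of dimension $p$ and codimension $q=n-p\geq 1$. We write $F=T\cF$ and $N=TM/F$. We fix finitely many foliation charts $(x,y)$ with range $B^p_2\times B^q_2$, each of which extends to a larger chart, such that the sets $B_1^p\times B_1^q$ cover $M$. The sets $\{y=\mathrm{const}\}$ are the \emph{plaques}. A \emph{leafwise tensor} is a section of a tensor bundle of $F$. When applied to leafwise tensors, the operators $d$, $\nabla$, $\divg$ and $\Delta$ are those of the leaves.

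\begin{definition}
For $l\geq 0$ and $0<\alpha<1$, let $\cX^{l,\alpha}$ be the Banach space of leafwise tensors of a given type whose restrictions to the plaques are uniformly bounded in $C^{l,\alpha}$. No regularity in $y$ is required. We set $\cX^\infty=\bigcap_l\cX^{l,\alpha}$. An element of $\cX^\infty$ is \emph{tangentially smooth} if it is continuous on $M$.
\end{definition}

By interpolation, all $x$-derivatives of a tangentially smooth tensor are continuous on $M$. Mollifying in charts, we can therefore approximate it by smooth tensors, uniformly together with any finite number of $x$-derivatives. Leafwise metrics are always assumed to be tangentially smooth. Any two of them are uniformly equivalent, and they make every leaf complete. The length of a leafwise path $\gamma$ is denoted by $\ell_g(\gamma)$.

The bundle $N$ carries the Bott connection along the leaves, for which the classes of the fields $\partial_{y^a}$ are parallel in every foliation chart. Parallel transport along a leafwise path $\gamma$ is the \emph{linear holonomy} $h_\gamma$. It depends only on the homotopy class of $\gamma$ in its leaf, with fixed endpoints. We measure its operator norm $\|h_\gamma\|$ in a fixed smooth metric $|\cdot|$ on $N$. For a leafwise 1-form $\beta$ we let $\osc_\gamma\beta$ be the supremum of $|\int_{\gamma'}\beta|$ over all subarcs $\gamma'$ of $\gamma$.

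\begin{definition}\label{defTame}
We say that $\cF$ has \emph{tame holonomy} if there are tangentially smooth leafwise closed 1-forms $\beta_1,\ldots,\beta_m$, $m\geq0$, with the following property. For every $\delta>0$ there is a constant $C$ such that
\begin{equation}\label{eqTame}
\ln\|h_\gamma\|\leq \delta\,\ell_g(\gamma)+C\Big(1+\sum_{i=1}^m\osc_\gamma\beta_i\Big)
\end{equation}
for all leafwise paths $\gamma$.
\end{definition}

This condition does not depend on the choice of the metrics on $F$ and $N$.

\begin{proposition}\label{propExamples}
The holonomy of $\cF$ is tame in each of the following cases.
\begin{itemize}
\item[1)] There are smooth parallel subbundles $0=N_0\subset N_1\subset\cdots\subset N_m=N$ such that each $N_i/N_{i-1}$ carries a smooth parallel conformal structure. This holds in particular if $q=1$, or if $\cF$ is transversely conformal.
\item[2)] $\cF$ is the horizontal foliation of a flat bundle $(\widetilde B\times Q)/\pi_1(B)$, where $B$ and $Q$ are closed and the image of $\pi_1(B)$ in $\mathrm{Diff}(Q)$ is abelian.
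\item[3)] There is a leafwise metric of positive Ricci curvature.
\end{itemize}
\end{proposition}

\begin{proof}
1) Choose a smooth metric $s_i$ in the conformal class on $N_i/N_{i-1}$, so that $\nabla s_i=2\beta_i\otimes s_i$. The form $\beta_i$ is leafwise closed because the connection is flat. Parallel transport in $N_i/N_{i-1}$ is an isometry multiplied by $\exp\int\beta_i$. After a choice of splitting $N\cong\bigoplus N_i/N_{i-1}$, the Bott connection is the direct sum connection plus a bounded strictly triangular term. The expansion of $h_\gamma$ in iterated integrals of this term terminates, and it yields
\[
\|h_\gamma\|\leq C\sum_{j=0}^{m-1}\frac{(C\ell_g(\gamma))^j}{j!}\exp\Big((j+1)\max_i\osc_\gamma\beta_i\Big).
\]
This implies \eqref{eqTame}.

2) Let $\beta_1,\ldots,\beta_m$ be the pullbacks of closed forms representing a basis of $H^1(B;\bR)$. Close up the projection of $\gamma$ to a loop in $B$ by paths of bounded length. The class of this loop in $H_1(B;\mathbb Z)$ has word length at most $C(1+\sum_i|\int_\gamma\beta_i|)$. Up to bounded factors, $h_\gamma$ is the differential of the corresponding diffeomorphism of $Q$, and the logarithm of its norm is bounded by a multiple of the word length.

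3) By Myers' theorem the universal covers of the leaves have uniformly bounded diameter. Hence every path is homotopic to one of bounded length, and $\|h_\gamma\|$ is bounded.
\end{proof}

\subsection{The Jang equation}

For a metric $g$ and a 1-form $Y$, either on a manifold or along the leaves, the \emph{weighted scalar curvature} is
\[
S(g,Y)=\scal^g+2\divg^gY-|Y|_g^2 .
\]
Let $\omega$ be a leafwise closed 1-form. Locally $\omega=df$, and the graph of $f$ in the product of the leaf with $\bR$ is determined up to vertical translations. Hence the quantities
\[
\gbar=g+\omega\otimes\omega,\qquad W=\sqrt{1+|\omega|_g^2},\qquad w=\frac{\omega^\sharp}{W},\qquad A=\frac{\nabla\omega}{W}
\]
are globally defined. Here $\gbar$ is the induced metric of the graph, $w$ is the horizontal part of its downward unit normal, and $A$ is its second fundamental form. We have $\gbar^{ij}=g^{ij}-w^iw^j$, and the mean curvature is $H=\gbar^{ij}A_{ij}=\divg^gw$. We set
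\[
\cJ(\omega)=H-Y(w).
\]
This is the Jang operator, with the trace of the second fundamental form of the initial data replaced by the drift term $Y(w)$. Its relevance lies in the following form of the Schoen--Yau identity \cite{PMT2}, which is derived in Appendix \ref{appIdentity}.

\begin{lemma}\label{lemSY}
Let $\xi=d\ln W$ and $\chi=\cJ(\omega)$. Then
\begin{align}
\Delta^{\gbar}\ln W&=|A|^2_{\gbar}+|\xi|^2_{\gbar}+\ric^g(w,w)+(\nabla_wY)(w)+\langle Y,\xi\rangle_{\gbar}+w(\chi),\label{eqJacobi}\\
S(\gbar,Y+\xi)&=S(g,Y)+|A|^2_{\gbar}+|\xi|^2_{\gbar}+\chi^2+2w(\chi).\label{eqSY}
\end{align}
\end{lemma}

\subsection{Preliminary considerations}\label{secHeuristic}

Suppose that $q=1$ and that the holonomy expands at a constant rate $\lambda$ with respect to an arclength parameter $\rho$ on the leaves. When the transversal direction is enlarged, the metric on $M$ comes to resemble $g+e^{2\lambda\rho}dy^2$. It contains a hyperbolic plane, which contributes $-2\lambda^2$ to the scalar curvature. If we replace $g$ by $g+df\otimes df$ with $f=\Lambda\rho$, this contribution becomes $-2\lambda^2/(1+\Lambda^2)$.

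In general $d\rho$ has to be replaced by a leafwise closed form, and an arbitrary choice of $f$ would destroy the scalar curvature of the leaves. In analogy with \cite{Sakovich}, we look for $f$ as the sum of a prescribed unbounded part and a bounded correction. Thus, given a tangentially smooth leafwise closed 1-form $\beta$ and $\tau>0$, we consider the regularized equation
\begin{equation}\label{eqJang}
\cJ(\beta+du)=\tau u
\end{equation}
for a function $u$ on $M$. The right hand side involves only the correction. As a result, the last term in \eqref{eqSY} is bounded from below by a quantity which is independent of $u$ and tends to zero with $\tau$.

\section{A priori estimates}\label{secApriori}

In this section and the next, $g$, $Y$ and $\beta$ are tangentially smooth, $\beta$ is leafwise closed, and $\tau>0$ is fixed. We begin with a substitute for the maximum principle in the absence of transversal continuity.

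\begin{lemma}\label{lemMax}
Let $v\in\cX^{2,\alpha}$ and let $\cL=a^{ij}\partial_i\partial_j+b^i\partial_i$ be a leafwise operator with bounded coefficients and $(a^{ij})\geq0$. If $v(z_\nu)\to\sup_Mv$, then $\limsup_\nu\cL v(z_\nu)\leq0$.
\end{lemma}

\begin{proof}
We may assume that the $z_\nu$ lie in the inner part of one chart. Let $e$ be a unit vector in the $x$-space and let $0<t<1$. Taylor's formula in the direction $\pm e$ gives
\[
t\,|\partial_ev(z_\nu)|+\tfrac{t^2}{2}\,\partial_e^2v(z_\nu)\leq\sup_Mv-v(z_\nu)+Ct^{2+\alpha}.
\]
Letting first $\nu\to\infty$ and then $t\to0$, we see that $\partial v(z_\nu)\to0$ and that the largest eigenvalue of $\partial^2v(z_\nu)$ has nonpositive upper limit.
\end{proof}

We will use the continuity method for the family of equations
\begin{equation}\label{eqAux}
\cJ(\sigma\beta+du)=\tau u,\qquad \sigma\in[0,1].
\end{equation}

\begin{lemma}\label{lemApriori}
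If $u\in\cX^{2,\alpha}$ solves \eqref{eqAux}, then $u\in\cX^\infty$. For every $l$, its norm in $\cX^{l,\alpha}$ is bounded by a constant independent of $\sigma$ and $u$.
\end{lemma}

\begin{proof}
Interior Schauder estimates on the plaques \cite[Theorem 6.17]{GT} show that $u\in\cX^\infty$. We write $\omega=\sigma\beta+du$ and let $C$ denote constants depending only on $g$, $Y$ and $\beta$.

\smallskip
1) \emph{$C^0$ bound.} The equation reads
\[
W^{-1}\gbar^{ij}\Hess^g_{ij}u=\tau u+Y(w)-\sigma W^{-1}\gbar^{ij}\nabla_i\beta_j ,
\]
and the last two terms are bounded by $C$. Lemma \ref{lemMax}, applied to $\pm u$, gives $\tau\sup_M|u|\leq C$.

\smallskip
2) \emph{Gradient bound.} We use \eqref{eqJacobi} with $\chi=\tau u$. Since $|w|_g<1$,
\[
w(u)=\frac{|\omega|_g^2}{W}-\sigma\beta(w)\geq W-1-|\beta|_g .
\]
Moreover, $|\xi|^2_{\gbar}+\langle Y,\xi\rangle_{\gbar}\geq-\tfrac14|Y|_g^2$. It follows that
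\[
\Delta^{\gbar}\ln W\geq\tau\,(W-1-|\beta|_g)-C .
\]
Lemma \ref{lemMax}, applied to $\ln W$, gives $\sup_MW\leq C(1+\tau^{-1})$.

\smallskip
3) \emph{Higher derivatives.} By 1) and 2), on each plaque $u$ is a uniformly $C^1$ bounded solution of a uniformly elliptic quasilinear equation whose coefficients are uniformly smooth. The interior estimate of Ladyzhenskaya and Ural'tseva \cite[Theorem 13.6]{GT} bounds a H\"older norm of $du$. The claim then follows from Schauder estimates.
\end{proof}

\section{The existence of a tangentially smooth solution}\label{secExistence}

We first treat the linear problem.

\begin{lemma}\label{lemLinear}
Let $\cL=a^{ij}\Hess^g_{ij}+b^i\partial_i$ be uniformly elliptic along the leaves, with coefficients in $\cX^\infty$. Then $\cL-\tau:\cX^{2,\alpha}\to\cX^{0,\alpha}$ is an isomorphism.
\end{lemma}

\begin{proof}
Injectivity follows from Lemma \ref{lemMax}. Let $\phi\in\cX^{0,\alpha}$. We solve $(\cL-\tau)v=\phi$ on each leaf separately. On a compact leaf this is standard. On a noncompact leaf we solve the equation with zero boundary values on an exhaustion by smooth bounded domains. In both cases the maximum principle gives $|v|\leq\tau^{-1}\sup_M|\phi|$. Interior Schauder estimates allow us to pass to the limit along the exhaustion, and they bound the $C^{2,\alpha}$ norm of the solution on all plaques by a uniform multiple of the norm of $\phi$.
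\end{proof}

The next lemma explains why solutions on different leaves fit together.

\begin{lemma}\label{lemContinuity}
Let $u\in\cX^\infty$ be a solution of
\[
a^{ij}(z,du)\Hess^g_{ij}u+b(z,du)=\tau u,
\]
where $a^{ij}$ and $b$ are continuous on $F^*$ and $(a^{ij})\geq0$. Then $u$ is tangentially smooth.
\end{lemma}

\begin{proof}
Let $u^*\geq u\geq u_*$ be the upper and lower semicontinuous envelopes of $u$ on $M$. The function $u^*-u_*$ is upper semicontinuous, so it attains its maximum $\kappa\geq0$ at some point $z_0$. We use a foliation chart centred at $z_0$.

Choose $(x_\nu,y_\nu)\to(0,0)$ with $u(x_\nu,y_\nu)\to u^*(z_0)$. A subsequence of the functions $u(\cdot,y_\nu)$ converges in $C^2$ near $x=0$ to a solution $v^*$ of the equation on the plaque $\{y=0\}$. It satisfies $v^*\leq u^*(\cdot,0)$, with equality at $x=0$. In the same way we find a solution $v_*\geq u_*(\cdot,0)$, with equality at $x=0$. Then $v^*-v_*$ has a local maximum with value $\kappa$ at $x=0$. At this point $dv^*=dv_*$ and $\Hess^gv^*\leq\Hess^gv_*$. Subtracting the two equations gives $\tau\kappa\leq0$. Hence $u^*=u_*$, and $u$ is continuous.
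\end{proof}

\begin{theorem}\label{thJang}
The equation \eqref{eqJang} has a tangentially smooth solution $u$. With $\omega=\beta+du$, the tangentially smooth tensors $\gbar=g+\omega\otimes\omega$ and $\bar Y=Y+d\ln W$ satisfy
\begin{equation}\label{eqLoss}
S(\gbar,\bar Y)\geq S(g,Y)-2\tau|\beta|_g .
\end{equation}
\end{theorem}

\begin{proof}
Let $I$ be the set of $\sigma\in[0,1]$ for which \eqref{eqAux} has a solution $u_\sigma\in\cX^{2,\alpha}$. It contains $0$, with $u_0=0$. The linearization of \eqref{eqAux} at a solution is of the form considered in Lemma \ref{lemLinear}, so $I$ is open by the implicit function theorem.

Let $\sigma,\sigma'\in I$. By Lemma \ref{lemApriori} and the mean value theorem, $v=u_\sigma-u_{\sigma'}$ satisfies $|\cL v-\tau v|\leq C|\sigma-\sigma'|$ for an operator $\cL$ as in Lemma \ref{lemMax}. Here $C$ does not depend on $\sigma$ and $\sigma'$. Therefore $\tau\sup_M|v|\leq C|\sigma-\sigma'|$. Interpolating with the bounds of Lemma \ref{lemApriori}, we see that $u_{\sigma_\nu}$ converges in $\cX^{2,\alpha}$ whenever $\sigma_\nu\in I$ converges. Thus $I$ is closed, and $1\in I$. The solution $u=u_1$ is tangentially smooth by Lemmas \ref{lemApriori} and \ref{lemContinuity}.

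Finally, we apply \eqref{eqSY} with $\chi=\tau u$. Since
\[
w(\chi)=\tau\Big(\frac{|\omega|_g^2}{W}-\beta(w)\Big)\geq-\tau|\beta|_g ,
\]
we obtain \eqref{eqLoss}.
\end{proof}

\section{The holonomy along the Jang graph}\label{secHolonomy}

The output $(\gbar,\bar Y)$ of Theorem \ref{thJang} is of the same kind as its input, so the construction can be repeated. We apply it once for each form in Definition \ref{defTame}.

\begin{proposition}\label{propStretch}
Let $\cF$ have tame holonomy, and let $g$ and $Y$ be tangentially smooth. For any $\varepsilon,\delta>0$ there are a smooth leafwise metric $\ghat\geq g$, a smooth leafwise 1-form $\hat Y$ and a constant $C\geq1$ such that $S(\ghat,\hat Y)\geq S(g,Y)-\varepsilon$ and
\begin{equation}\label{eqGrowth}
\|h_\gamma\|\leq Ce^{\delta\ell_{\ghat}(\gamma)}\qquad\text{for all leafwise paths }\gamma .
\end{equation}
\end{proposition}

\begin{proof}
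Let $C_0$ be the constant in \eqref{eqTame} corresponding to $\delta/2$. Choose $\Lambda>0$ with $mC_0/\Lambda\leq\delta/2$, and then $\tau>0$ with $2\tau\Lambda\sum_i\sup_M|\beta_i|_g\leq\varepsilon/2$. Set $(g_0,Y_0)=(g,Y)$. For $i=1,\ldots,m$, apply Theorem \ref{thJang} to $(g_{i-1},Y_{i-1})$ and the form $\Lambda\beta_i$. This gives $u_i$ and $(g_i,Y_i)$ with
\[
g_i=g_{i-1}+\omega_i\otimes\omega_i,\qquad\omega_i=\Lambda\beta_i+du_i .
\]
Since the metrics increase, we have $|\beta_i|_{g_{i-1}}\leq|\beta_i|_g$. Hence \eqref{eqLoss} yields $S(g_m,Y_m)\geq S(g,Y)-\varepsilon/2$.

Approximate $g_m$ and $Y_m$ by smooth tensors, and multiply the metric by a constant slightly larger than one. We obtain smooth $\ghat\geq g_m$ and $\hat Y$ with $S(\ghat,\hat Y)\geq S(g,Y)-\varepsilon$. As $|\omega_i|_{\ghat}\leq1$, every leafwise path satisfies
\[
\Lambda\osc_\gamma\beta_i\leq\ell_{\ghat}(\gamma)+2\sup_M|u_i| .
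\]
Inserting this into \eqref{eqTame} and using $\ell_g\leq\ell_{\ghat}$, we obtain \eqref{eqGrowth}.
\end{proof}

The constant $C$ in \eqref{eqGrowth} depends on $\sup_M|u_i|$, which may be as large as $\tau^{-1}$. It is therefore essential that $C$ does not enter the next estimate.

For a smooth metric $s$ on $N$ and $X\in F$ we define the $s$-symmetric endomorphism $k_X=\tfrac12s^{-1}\nabla_Xs$ of $N$, using the Bott connection. We write $|k|^2=\sum_i\tr(k_{e_i}^2)$, where $e_1,\ldots,e_p$ is a $\ghat$-orthonormal basis of $F$. The following proof combines a classical construction of adapted norms \cite{RS} with the Binet--Legendre ellipsoid \cite{MT}.

\begin{proposition}\label{propTransversal}
Let $\ghat$ be a smooth leafwise metric satisfying \eqref{eqGrowth}. Then there is a smooth metric $s$ on $N$ with $|k|^2\leq16\,pq\,(q+1)^2\delta^2$.
\end{proposition}

\begin{proof}
We write $\ell=\ell_{\ghat}$ and proceed in three steps.

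\smallskip
\emph{Step 1: a slowly varying norm.} For $v\in N_z$ let
\[
\|v\|=\sup_\gamma e^{-2\delta\ell(\gamma)}|h_\gamma v|,
\]
where $\gamma$ ranges over the leafwise paths starting at $z$. This is a norm on each fibre, and $|v|\leq\|v\|\leq C|v|$. By \eqref{eqGrowth}, paths longer than $L=\delta^{-1}\ln C$ do not affect the supremum. Since the leaves are complete, every path is homotopic in its leaf to a geodesic which is no longer. The supremum may therefore be taken over the geodesics $t\mapsto\exp_z(tX)$, $t\in[0,1]$, with $X\in F_z$ and $|X|_{\ghat}\leq L$. Their holonomy depends continuously on $X\in F$, so $\|\cdot\|$ is continuous on $N$. Concatenating and reversing paths, we find
\begin{equation}\label{eqNorm}
e^{-2\delta\ell(\gamma)}\|v\|\leq\|h_\gamma v\|\leq e^{2\delta\ell(\gamma)}\|v\| .
\end{equation}

\smallskip
\emph{Step 2: a slowly varying continuous metric.} Let $B_z\subset N_z$ be the unit ball of $\|\cdot\|$. We define a continuous metric $s_0$ on $N$ through its dual,
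\[
s_0^{-1}(\eta,\eta)=\frac{1}{\mathrm{vol}(B_z)}\int_{B_z}\eta(v)^2\,dv,\qquad\eta\in N_z^* .
\]
This is independent of the choice of Lebesgue measure on $N_z$, and it is natural under linear isomorphisms. If two balls satisfy $e^{-t}B\subset B'\subset e^tB$, then the integrals differ by a factor of at most $e^{(q+2)t}$, and the volumes by a factor of at most $e^{qt}$. With $\kappa=4(q+1)\delta$, it follows from \eqref{eqNorm} that
\begin{equation}\label{eqS0}
e^{-\kappa\ell(\gamma)}s_0\leq h_\gamma^*s_0\leq e^{\kappa\ell(\gamma)}s_0 .
\end{equation}

\smallskip
\emph{Step 3: smoothing.} In a foliation chart we regard $s_0$ as a matrix with respect to the parallel frame $\partial_{y^a}$. By \eqref{eqS0} this matrix is Lipschitz along the plaques, and $\pm\partial_Xs_0\leq\kappa|X|_{\ghat}\,s_0$ holds in the sense of distributions for every constant vector $X$ in the $x$-space. Mollify in $(x,y)$ at scale $r$. Since $\ghat$ is continuous, the result $s_r$ satisfies
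\[
\pm\partial_Xs_r\leq(1+o(1))\,\kappa\,|X|_{\ghat}\,s_r ,
\]
and $s_r\to s_0$ locally uniformly as $r\to0$.

Let $s=\sum_j\zeta_js_{r,j}$, where $\{\zeta_j\}$ is a partition of unity subordinate to the charts. The terms of $\nabla_Xs$ which contain $d\zeta_j$ add up to $\sum_jd\zeta_j(X)(s_{r,j}-s_0)$, which tends to zero uniformly for unit vectors $X$. For small $r$ we therefore have $\pm\nabla_Xs\leq2\kappa|X|_{\ghat}\,s$. The eigenvalues of $k_X$ are then bounded by $\kappa|X|_{\ghat}$, so $|k|^2\leq pq\kappa^2$.
\end{proof}

\section{The conformal structure of the adiabatic metric}\label{secConformal}

We now pass from the leaves to $M$. Let $\ghat$, $\hat Y$ and $s$ be smooth, and identify $N$ with a fixed smooth complement of $F$ in $TM$. We consider the metrics
\[
G_t=\ghat\oplus t^{-2}s,\qquad t>0,
\]
as in the theory of adiabatic limits, cf.\ \cite{LiuZhang}. Let $\vartheta$ be the leafwise 1-form $\vartheta(X)=\tr k_X$. Let $Z$ be the 1-form on $M$ which equals $\hat Y+\vartheta$ on $F$ and vanishes on $N$.

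\begin{proposition}\label{propAdiabatic}
As $t\to0$ we have $S(G_t,Z)\to S(\ghat,\hat Y)-|k|^2$ uniformly on $M$.
\end{proposition}

\begin{proof}
In a foliation chart the complement is the common kernel of 1-forms $\theta^i=dx^i+a^i_b\,dy^b$, and
\[
G_t=\ghat_{ij}\theta^i\theta^j+t^{-2}s_{ab}\,dy^ady^b,\qquad Z=(\hat Y_i+\vartheta_i)\,\theta^i .
\]
Near a plaque $\{y=y_0\}$ we substitute $y=y_0+t\eta$, so that $\theta^i=dx^i+t\,a^i_b\,d\eta^b$. In the coordinates $(x,\eta)$, the tensors $G_t$ and $Z$ converge in $C^2$ on compact sets, uniformly in $y_0$, to
\[
G_0=\ghat_{ij}(x,y_0)\,dx^idx^j+s_{ab}(x,y_0)\,d\eta^ad\eta^b,\qquad Z_0=(\hat Y_i+\vartheta_i)(x,y_0)\,dx^i .
\]
The metric $G_0$ is a Riemannian submersion onto the plaque, with flat fibres and integrable horizontal distribution. The shape operator of the fibres in the direction $X$ is $k_X$, and $\vartheta=d\ln\sqrt{\det s_{ab}}$. Hence
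\begin{align*}
\scal^{G_0}&=\scal^{\ghat}-2\divg^{\ghat}\vartheta-|\vartheta|^2_{\ghat}-|k|^2,\\
\divg^{G_0}Z_0&=\divg^{\ghat}(\hat Y+\vartheta)+\langle\vartheta,\hat Y+\vartheta\rangle_{\ghat}.
\end{align*}
In $\scal^{G_0}+2\divg^{G_0}Z_0-|\hat Y+\vartheta|^2_{\ghat}$ all terms involving $\vartheta$ cancel, and the claim follows.
\end{proof}

Since $M$ is closed, the drift can now be integrated away.

\begin{lemma}\label{lemConformal}
For any metric $G$, 1-form $Z$ and smooth function $\varphi$ on $M$,
\begin{equation}\label{eqIntegral}
\int_M\big(4|d\varphi|_G^2+\scal^G\varphi^2\big)\,d\mu^G\geq\int_MS(G,Z)\,\varphi^2\,d\mu^G .
\end{equation}
If $n\geq3$ and $S(G,Z)>0$, then $G$ is conformal to a metric of positive scalar curvature.
\end{lemma}

\begin{proof}
Integration by parts shows that the difference of the two sides of \eqref{eqIntegral} is $\int_M|2d\varphi+\varphi Z|_G^2\,d\mu^G$. Suppose that $S(G,Z)>0$. Since $4\frac{n-1}{n-2}>4$, the first eigenvalue of $-4\frac{n-1}{n-2}\Delta^G+\scal^G$ is positive. If $\varphi>0$ is a first eigenfunction, then $\varphi^{4/(n-2)}G$ has positive scalar curvature.
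\end{proof}

\section{Positive scalar curvature on foliated manifolds}\label{secPositivity}

The first part of Theorem \ref{thMain} is the case $Y=0$ of the following more precise statement. Recall that foliations of codimension one have tame holonomy by Proposition \ref{propExamples}.

\begin{theorem}\label{thPositivity}
Let $\cF$ have tame holonomy, let $n\geq3$, and let $g$ and $Y$ be tangentially smooth. For every $\varepsilon>0$ there are a smooth Riemannian metric $G$ on $M$, with $G\geq g$ on $F$, and a smooth 1-form $Z$ such that
\[
S(G,Z)\geq S(g,Y)-\varepsilon\qquad\text{on }M .
\]
In particular, if $S(g,Y)>0$, then $M$ admits a metric of positive scalar curvature.
\end{theorem}

\begin{proof}
Choose $\delta>0$ with $16\,pq\,(q+1)^2\delta^2\leq\varepsilon/3$. Let $(\ghat,\hat Y)$ be given by Proposition \ref{propStretch} for $\varepsilon/3$ and $\delta$, and let $s$ be given by Proposition \ref{propTransversal}. Then
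\[
S(\ghat,\hat Y)-|k|^2\geq S(g,Y)-\tfrac{2\varepsilon}{3}.
\]
By Proposition \ref{propAdiabatic} we may take $G=G_t$ for small $t$. If the continuous function $S(g,Y)$ is positive, we choose $\varepsilon$ smaller than its minimum and apply Lemma \ref{lemConformal}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corFour}]
The case $p=n$ is trivial, and $p\leq1$ cannot occur since such leaves have zero scalar curvature. If $p=2$, the leaves have positive Ricci curvature. If $p=3$ and $n=4$, the codimension is one. In both cases the holonomy is tame by Proposition \ref{propExamples}, so Theorem \ref{thPositivity} applies.
\end{proof}

We give two examples which are outside the scope of the spinorial obstructions mentioned in the introduction. Recall that a closed connected manifold has a foliation of codimension one if and only if its Euler characteristic vanishes \cite{Thurston}.

\begin{cor}
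The manifolds
\[
T^5\,\#\,\big(SU(3)/SO(3)\big)\qquad\text{and}\qquad K3\,\#\,2\,\overline{\mathbb{CP}}{}^2\,\#\,13\,(S^1\times S^3)
\]
have foliations of codimension one, but none whose leaves have positive scalar curvature.
\end{cor}

\begin{proof}
Both manifolds have Euler characteristic zero. By Theorem \ref{thMain} it suffices to show that neither admits a metric of positive scalar curvature. The first maps to $T^5$ with degree one, so this follows from \cite{SYStructure}. If the second had such a metric, then by surgery on thirteen circles \cite{GL}, \cite{SYStructure} so would $K3\,\#\,2\,\overline{\mathbb{CP}}{}^2$. This is a K\"ahler surface with $b^+=3$, and its Seiberg--Witten invariants exclude positive scalar curvature \cite{Witten}.
\end{proof}

In codimension two we obtain a weaker conclusion without any assumption on the holonomy.

\begin{cor}
Let $\cF$ have codimension two and a leafwise metric of positive scalar curvature. Then the circle bundle $\mathbb P(N)$ of lines in $N$ admits a metric of positive scalar curvature. In particular, if $N$ is trivial, then so does $M\times S^1$.
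\end{cor}

\begin{proof}
The Bott connection lifts $\cF$ to a foliation of $\mathbb P(N)$ whose leaves cover those of $\cF$. Its transition maps have the form $(y,[v])\mapsto(\psi(y),[d\psi(v)])$. Their differentials preserve the vertical line, and also the plane of vectors that project into the line $[v]$. The normal bundle of the lifted foliation therefore has a parallel filtration with one-dimensional quotients. The claim follows from Proposition \ref{propExamples} and Theorem \ref{thPositivity}.
\end{proof}

\begin{remark}\label{remOpen}
Tameness was used only in Proposition \ref{propStretch}. For a general foliation the transversal metrics at a point form the symmetric space $GL(q,\bR)/O(q)$, and one would like to take the graph of a section of the corresponding bundle. The identity \eqref{eqSY} is specific to graphs of codimension one, and we do not know a substitute for it. For this reason Question \ref{qMain} remains open for $q\geq2$ and $n\geq5$ when the holonomy is not tame.
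\end{remark}

\section{Rigidity}\label{secRigidity}

It remains to prove the second part of Theorem \ref{thMain}. We use the familiar deformation in the direction of the Ricci tensor, cf.\ \cite{KW}, together with a drift which spreads the gain in scalar curvature along the leaves.

\begin{theorem}\label{thRigidity}
Let $\cF$ have tame holonomy, let $n\geq3$, and let $g$ be a leafwise metric with $\scal^g\geq0$. If no leaf is Ricci flat, then $M$ admits a metric of positive scalar curvature.
\end{theorem}

\begin{proof}
By Lemma \ref{lemLinear}, Schauder estimates and Lemma \ref{lemContinuity}, there is a tangentially smooth solution of
\[
\Delta^g\phi-\phi=-|\ric^g|_g^2 .
\]
Lemma \ref{lemMax} shows that $\phi\geq0$. If $\phi$ vanished at a point, then by the strong maximum principle it would vanish on the leaf through that point, and this leaf would be Ricci flat. Hence $\min_M\phi>0$.

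For small $t>0$ we set
\[
g_t=g-t\,\ric^g,\qquad Y_t=t\,d\big(\tfrac12\phi-\tfrac14\scal^g\big).
\]
The first variation of scalar curvature and the contracted Bianchi identity give
\[
\scal^{g_t}=\scal^g+t\big(\tfrac12\Delta^g\scal^g+|\ric^g|_g^2\big)+O(t^2),
\]
uniformly on $M$. Consequently,
\[
S(g_t,Y_t)=\scal^g+t\big(|\ric^g|_g^2+\Delta^g\phi\big)+O(t^2)=\scal^g+t\phi+O(t^2).
\]
This is positive for small $t$, and Theorem \ref{thPositivity} applies.
\end{proof}

\appendix

\section{The Schoen--Yau identity with a drift}\label{appIdentity}

Here we prove Lemma \ref{lemSY}. The statement is local, so we may assume that $\omega=df$ on a Riemannian manifold $(L,g)$. The Gauss equation for the graph of $f$ in $L\times\bR$ is
\begin{equation}\label{eqGauss}
\scal^{\gbar}=\scal^g-2\,\ric^g(w,w)+H^2-|A|^2_{\gbar}.
\end{equation}
The function $W^{-1}$ is the normal component of the vertical Killing field. It therefore satisfies
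\[
\Delta^{\gbar}W^{-1}+\big(|A|^2_{\gbar}+\ric^g(w,w)\big)W^{-1}=-W^{-1}w(H),
\]
see \cite{PMT2}. Equivalently,
\begin{equation}\label{eqLogW}
\divg^{\gbar}\xi=\Delta^{\gbar}\ln W=|A|^2_{\gbar}+|\xi|^2_{\gbar}+\ric^g(w,w)+w(H).
\end{equation}

A direct computation gives $\nabla_iw^k=\gbar^{kj}A_{ij}$ and $\xi_i=A_{ij}w^j$, and it shows that the Christoffel symbols of $\gbar$ and $g$ differ by $w^kA_{ij}$. With the notation $\upsilon=Y(w)$ we deduce
\begin{align}
w(\upsilon)&=(\nabla_wY)(w)+\langle Y,\xi\rangle_{\gbar},\label{eqWY}\\
\divg^{\gbar}Y&=\divg^gY-(\nabla_wY)(w)-H\upsilon .\label{eqDivY}
\end{align}
Since $H=\upsilon+\chi$, the identity \eqref{eqJacobi} follows from \eqref{eqLogW} and \eqref{eqWY}.

Next we combine \eqref{eqGauss}, \eqref{eqJacobi} and \eqref{eqDivY} to get
\begin{align*}
\scal^{\gbar}+2\divg^{\gbar}(Y+\xi)={}&\scal^g+2\divg^gY+|A|^2_{\gbar}+2|\xi|^2_{\gbar}+2\langle Y,\xi\rangle_{\gbar}\\
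&+H^2-2H\upsilon+2w(\chi).
\end{align*}
Here $H^2-2H\upsilon=\chi^2-\upsilon^2$. Subtracting
\[
|Y+\xi|^2_{\gbar}=|Y|_g^2-\upsilon^2+2\langle Y,\xi\rangle_{\gbar}+|\xi|^2_{\gbar}
\]
from both sides, we arrive at \eqref{eqSY}.

\begin{thebibliography}{99}

\bibitem{BH} M.-T. Benameur and J. L. Heitsch, \emph{Enlargeability, foliations, and positive scalar curvature}, Invent. Math. \textbf{215} (2019), 367--382.

\bibitem{BW} S. Brendle and Y. Wang, \emph{On the spacetime positive energy theorem in arbitrary dimension}, arXiv:2604.18561.

\bibitem{Connes} A. Connes, \emph{Cyclic cohomology and the transverse fundamental class of a foliation}, Geometric methods in operator algebras (Kyoto, 1983), Pitman Res. Notes Math. Ser. 123, Longman, 1986, 52--144.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem{Gromov} M. Gromov, \emph{Four lectures on scalar curvature}, Perspectives in scalar curvature, Vol. 1, World Scientific, 2023, 1--514.

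\bibitem{GL} M. Gromov and H. B. Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. \textbf{111} (1980), 423--434.

\bibitem{KW} J. L. Kazdan and F. W. Warner, \emph{Prescribing curvatures}, Proc. Sympos. Pure Math. 27, Part 2, Amer. Math. Soc., 1975, 309--319.

\bibitem{LiuZhang} K. Liu and W. Zhang, \emph{Adiabatic limits and foliations}, Contemp. Math. \textbf{279} (2001), 195--208.

\bibitem{MT} V. S. Matveev and M. Troyanov, \emph{The Binet--Legendre metric in Finsler geometry}, Geom. Topol. \textbf{16} (2012), 2135--2170.

\bibitem{OpenAI} OpenAI, \emph{Positive scalar curvature forces rational inessentiality}, preprint, 2026, github.com/openai/math.

\bibitem{Perelman} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem{Raede} D. R\"ade, \emph{Scalar and mean curvature comparison via $\mu$-bubbles}, Calc. Var. Partial Differential Equations \textbf{62} (2023), Paper No. 187.

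\bibitem{Rosenberg} J. Rosenberg, \emph{Manifolds of positive scalar curvature: a progress report}, Surveys in differential geometry XI, International Press, 2007, 259--294.

\bibitem{RS} G.-C. Rota and G. Strang, \emph{A note on the joint spectral radius}, Indag. Math. \textbf{22} (1960), 379--381.

\bibitem{Sakovich} A. Sakovich, \emph{The Jang equation and the positive mass theorem in the asymptotically hyperbolic setting}, Comm. Math. Phys. \textbf{386} (2021), 903--973.

\bibitem{SYStructure} R. Schoen and S.-T. Yau, \emph{On the structure of manifolds with positive scalar curvature}, Manuscripta Math. \textbf{28} (1979), 159--183.

\bibitem{PMT2} R. Schoen and S.-T. Yau, \emph{Proof of the positive mass theorem. II}, Comm. Math. Phys. \textbf{79} (1981), 231--260.

\bibitem{Stolz} S. Stolz, \emph{Simply connected manifolds of positive scalar curvature}, Ann. of Math. \textbf{136} (1992), 511--540.

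\bibitem{SWZ} G. Su, X. Wang and W. Zhang, \emph{Nonnegative scalar curvature and area decreasing maps on complete foliated manifolds}, J. Reine Angew. Math. \textbf{790} (2022), 85--113.

\bibitem{Thurston} W. P. Thurston, \emph{Existence of codimension-one foliations}, Ann. of Math. \textbf{104} (1976), 249--268.

\bibitem{WZ} G. Wang and Y. Zhang, \emph{Stability of the Riemannian positive mass theorem in all dimensions}, arXiv:2609.01540.

\bibitem{Witten} E. Witten, \emph{Monopoles and four-manifolds}, Math. Res. Lett. \textbf{1} (1994), 769--796.

\bibitem{Zhang} W. Zhang, \emph{Positive scalar curvature on foliations}, Ann. of Math. \textbf{185} (2017), 1035--1068.

\bibitem{ZhangEnl} W. Zhang, \emph{Positive scalar curvature on foliations: the enlargeability}, Geometric analysis, Progr. Math. 333, Birkh\"auser, 2020, 537--544.

\end{thebibliography}

\end{document}
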